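\documentclass{article}

\usepackage{fullpage}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\gp}[1]{\langle#1\rangle}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\mk}[1]{\,{\bullet_{#1}}\,}
\newcommand{\Nov}[1]{\widehat{\QQ #1}{}^{\phi}}

\theoremstyle{definition}
\newtheorem{de}{Definition}[section]
\newtheorem{lem}[de]{Lemma}
\newtheorem{prop}[de]{Proposition}
\newtheorem{theo}[de]{Theorem}
\newtheorem{cor}[de]{Corollary}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}

\title{Milnor invariants classify welded string links up to concordance}
\author{Claude}
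\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two welded string links are concordant if and only if they have the same Milnor invariants, and that a welded link is concordant to the unlink if and only if all its Milnor invariants vanish. The first statement answers a question of B. Colombari, who classified these objects up to $w_q$--concordance. The main step is a result in group theory: every finitely generated parafree group is finitely presented, has cohomological dimension at most $2$ and has trivial second homology. This proves the Strong Parafree Conjecture.
\end{abstract}

\section*{Introduction}

The invariants introduced by J. Milnor in~\cite{Mil} record the longitudes of a link in the nilpotent quotients of its group. They are concordance invariants, but they are far from determining the concordance class of a classical link, since they vanish on all knots. This objection disappears in welded knot theory, where every knot and every long knot is slice, by results of H. Boden and M. Chrisman~\cite{BC} and of R. Gaudreau~\cite{Gau}. \\

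In~\cite{Col}, B. Colombari proved that two welded string links have the same Milnor invariants of length $\leq q$ if and only if they are $w_q$--concordant. This means that they are related by concordances and by surgeries along the w-trees of degree $\geq q$ of J-B. Meilhan and A. Yasuhara~\cite{MY}. B. Audoux, J-B. Meilhan and A. Yasuhara obtained an analogous classification up to self $w_k$--concordance, by the invariants in which no index is repeated more than $k$ times~\cite{AMYk}. In both results, the surgeries serve to discard the error terms of an inductive process which need not stop. Colombari asked, at the end of Section 2 of~\cite{Col}, whether the whole family of Milnor invariants is complete for concordance alone. We show that it is.

\begin{introthm}\label{T1}
Two welded string links are concordant if and only if they have the same Milnor invariants.
\end{introthm}

In particular, this describes the information that Milnor invariants carry on classical objects.

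\begin{introcor}\label{C1}
Two classical string links have the same Milnor invariants if and only if they are concordant as welded string links.
\end{introcor}

Several equivalence relations which were known to be implied by concordance turn out to coincide with it, among them the cut-concordance of~\cite{AMYcut}.

\begin{introcor}\label{C2}
For two welded string links, the following are equivalent:
\begin{enumerate}[nosep]
\item they are concordant;
\item they are cut-concordant;
\item they are $w_q$--concordant for every $q$;
\item no finite type concordance invariant distinguishes them.
\end{enumerate}
Moreover, there is an algorithm which decides whether these conditions hold.
\end{introcor}

To prove Theorem~\ref{T1}, one has to turn infinitely many equalities in nilpotent quotients into a single finite sequence of moves. The difficulty is algebraic. A group is \emph{parafree} if it is residually nilpotent and has the same nilpotent quotients as a free group. These groups were introduced by G. Baumslag~\cite{Bau67,Bau05}. His Parafree Conjecture predicts that $H_2(P;\ZZ)=0$ for every finitely generated parafree group $P$, and its strong form adds that $P$ has cohomological dimension at most $2$. The relevance of this conjecture to link concordance goes back to T. Cochran~\cite{Coc} and J. Levine~\cite{Lev}. Recently, S. Fisher, M. Linton and P. S\'anchez-Peralta showed that a finitely generated parafree group of cohomological dimension at most $2$ satisfies the conjecture exactly when it is coherent~\cite{FLS}, while V. Ionin and R. Mikhailov disproved the analogues for Lie rings and for associative algebras~\cite{IM}. We prove the conjecture for groups, together with the finite presentability that we also need.

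\begin{introthm}\label{T2}
Let $P$ be a finitely generated parafree group or, more generally, a finitely generated residually--$p$ group with free pro--$p$ completion, for some prime $p$. Then $P$ is finitely presented, has cohomological dimension at most $2$, and satisfies $H_2(P;\ZZ)=0$.
\end{introthm}

The proof starts from D. Kielak's work on virtual fibring~\cite{Kie}. We use it to find a finite index subgroup of $P$ whose generators obey a recursion over a free group. This recursion has one solution in a free pro--$p$ group, and another one in a limit of discrete free groups, obtained by iterating it. The key observation is that the two solutions are expansions of the same rational functions at two different points, so that they satisfy the same relations. This forces the subgroup to split as an HNN extension of a free group. \\

For links, we obtain the following statement, in which $w_q$--concordance is again replaced by concordance.

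\begin{introcor}\label{C3}
A classical or welded link has all its Milnor invariants equal to zero if and only if it is concordant to the unlink as a welded link. There is an algorithm which decides whether this is the case.
\end{introcor}

Unlike string links, arbitrary welded links are not classified by nilpotent data. We end the paper with two $3$--component welded links which are $w_q$--concordant for every $q$ but are not concordant. \\

Section~\ref{Sec1} collects the algebraic results that we quote, and sets up a notation for diagrams and concordances. Section~\ref{Sec2} contains the proof of Theorem~\ref{T2}, and involves no diagrams. In Section~\ref{Sec3} we construct concordances of string links and prove Theorem~\ref{T1}. Section~\ref{Sec4} deals with links.

\section{Notations and settings}\label{Sec1}

\subsection{Algebraic notions}\label{Sec11}

We write $a^b:=b^{-1}ab$ and $[a,b]:=a^{-1}b^{-1}ab$. The lower central series of a group $G$ is denoted by $(\G_qG)_{q\geq1}$, and we set $N_qG:=G/\G_qG$ and $\G_\omega G:=\bigcap_q\G_qG$. The free group on $m_1,\ldots,m_n$ is denoted by $F_n$. Homology has integer coefficients unless otherwise stated.

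\begin{theo}[Stallings~\cite{Sta}]\label{stallings}
For a normal subgroup $R$ of $G$, there is an exact sequence
$$H_2(G/R)\to R/[G,R]\to H_1(G)\to H_1(G/R)\to0.$$
A homomorphism which is bijective on $H_1$ and surjective on $H_2$ is bijective on all the quotients $N_q$.
\end{theo}

Fix a prime $p$. We use the following standard facts on free pro--$p$ groups (see~\cite{RZ,Ser}). Closed subgroups of such a group are free pro--$p$. An open subgroup of index $k$ in a free pro--$p$ group of finite rank $d$ has rank $1+k(d-1)$. The \emph{Magnus expansion} $x\mapsto1+X_x$ continuously embeds the free pro--$p$ group on a finite set into the algebra of power series over $\FF_p$ in non-commuting variables $X_x$. The same formula embeds the discrete free group on an arbitrary set. \\

A finitely generated parafree group $P$ satisfies the general hypothesis of Theorem~\ref{T2}. Indeed, it is residually (finitely generated torsion-free nilpotent), hence residually--$p$. A homomorphism $F_n\to P$ which is bijective on $H_1$ is onto every $N_qP\cong N_qF_n$. It is therefore bijective on these quotients by the Hopf property, and hence on pro--$p$ completions. \\

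We also need two results on matrices over group rings. Let $G$ be a finitely generated group, and $G=G_0\supset G_1\supset\cdots$ a chain of finite index normal subgroups with trivial intersection. Let $J$ be an $r\times r$ matrix over $\ZZ G$, acting on row vectors by right multiplication.

\begin{theo}[L\"uck~\cite{Luck}]\label{luck}
The von Neumann dimension of the kernel of $J$ on $\ell^2(G)^r$ is the limit of $\dim_\QQ\ker J_s/[G:G_s]$, where $J_s$ is the endomorphism of $\QQ[G/G_s]^r$ induced by $J$.
\end{theo}

The chain is a \emph{RFRS chain} if $G_{s+1}$ contains the kernel of $G_s\to H_1(G_s;\QQ)$ for every $s$. Given a non-zero homomorphism $\phi:H\to\RR$, the \emph{Novikov ring} $\Nov{H}$ consists of the formal sums $\sum c_hh$, with $c_h\in\QQ$, which have finitely many terms with $\phi(h)\leq C$ for every $C$.

\begin{theo}[Kielak~\cite{Kie}]\label{kielak}
Suppose that $G\neq1$, that $(G_s)$ is a RFRS chain, and that the kernel of $J$ on $\ell^2(G)^r$ has von Neumann dimension $0$. Then there exist a term $H=G_s$ of the chain and a non-empty open subset $U\subset H^1(H;\RR)\setminus\{0\}$ such that, for all $\phi\in U$,
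$$\Nov{H}\otimes_{\ZZ H}\big((\ZZ G)^r/(\ZZ G)^rJ\big)=0.$$
\end{theo}

This is Theorem 5.2 of~\cite{Kie}, applied to the two-term complex given by $J$. The hypothesis says that this complex is acyclic over the Linnell skew field of $G$. It matters for us that $H$ is a term of the prescribed chain. This is how $H$ is obtained in~\cite{Kie}, from Theorem 4.13 there, which expresses the elements of the Linnell skew field over Novikov rings of the groups $G_s$. See also~\cite[Section 5]{Fis} for an account relative to a fixed chain, and~\cite{OS} for another proof of Kielak's theorem.

\subsection{Representations of welded links and welded string links}\label{Sec12}

Welded links and string links are virtual diagrams on $n$ ordered and oriented circles, respectively intervals, up to the welded Reidemeister moves. Equivalently, they are Gauss diagrams up to Reidemeister moves and the exchange of adjacent overcrossings; see~\cite{ABMW,Col}. We use the following notation, which is a variant of the $1$--dimensional cut-diagrams of~\cite{AMYcut}.

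\begin{de}
A \emph{word diagram} is a compact oriented $1$--manifold carrying finitely many distinct points of two kinds. The \emph{marks} have distinct names, and the mark named $a$ is written $\mk{a}$. Each \emph{head} has a label $a^{\eps}$, where $a$ is the name of a mark and $\eps=\pm1$. It stands for an undercrossing of sign $\eps$ whose overcrossing lies next to $\mk{a}$.
\end{de}

The order of the overcrossings next to a mark is irrelevant, so a word diagram defines a welded object. Every virtual diagram is obtained in this way, by putting a mark on each arc. We describe a component by listing its marks and labels in order. The $i^{th}$ strand of a string link is always assumed to begin with a mark named $m_i$. The following operations do not change the welded object:
\begin{enumerate}[label=(W\arabic*),nosep]
\item inserting or deleting a head $a^{\pm1}$ next to $\mk{a}$;
\item inserting or deleting two adjacent heads $a^{\eps}a^{-\eps}$;
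\item if the diagram contains a segment $\mk{a}u\mk{b}$, where $u$ is a word, replacing a head $b^{\eps}$ which lies \emph{outside this segment} by the heads $u^{-1}a^{\eps}u$.
\end{enumerate}
The first two are the moves R1 and R2. For the third, slide the overcrossing of the head $b^\eps$ backwards from $\mk{b}$ to $\mk{a}$. It passes each head $c^{\pm 1}$ of $u$ by one R2 and one R3 move, whose effect is to conjugate by $c^{\pm1}$ (compare the proof of the classification of sorted presentations in~\cite[Section 3.2]{Col}). \\

Let $D$ be a word diagram with a mark on every component. Its Wirtinger group $G_D$ is generated by the marks, with one relation $b=a^u$ for each pair of consecutive marks $\mk{a}u\mk{b}$. Suppose that $D$ is a string link. Let $\lambda_i$ be the word read along the $i^{th}$ strand, and $k_i$ the total exponent in $\lambda_i$ of the marks of that strand. The $i^{th}$ \emph{longitude} is $\ell_i:=m_i^{-k_i}\lambda_i\in G_D$. The natural map $F_n\to G_D$ is bijective on every $N_q$ (see Section~\ref{Sec31}). For $q>k$, the \emph{Milnor invariant} $\mu_{i_1\cdots i_kj}(D)$ is the coefficient of $X_{m_{i_1}}\cdots X_{m_{i_k}}$ in the integral Magnus expansion of $\ell_j\in N_qG_D\cong N_qF_n$. Thus two string links have the same Milnor invariants exactly when their longitudes agree in $N_qF_n$ for every $q$.

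\subsection{Welded concordance}\label{Sec13}

We follow the definitions of~\cite{BC,Gau,Col}. A cobordism is a finite sequence of diagrams, each obtained from the previous one by a welded move, by the birth or death of a circle without crossings, or by an oriented saddle. It traces out an abstract surface. The cobordism is a \emph{concordance} if this surface consists of $n$ disks for string links, or $n$ annuli for links, the $i^{th}$ of which joins the $i^{th}$ components of the two ends. We write $D\sim D'$ for concordant diagrams. This is an equivalence relation.

Virtual moves can bring any two points of a diagram next to each other with compatible orientations. A saddle can therefore \emph{split} any segment of a strand off as a circle, or \emph{merge} a circle into a strand at any point. If some circles are born and each of them is later merged into a strand, the surface is still a union of disks. The same holds if some circles are split off and each of them later dies. These are the only concordances that we construct.

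\begin{prop}[\cite{Chr,AMYcut}, see also {\cite[Section 2]{Col}}]\label{invariance}
The Milnor invariants of welded string links and of welded links are invariant under concordance.
\end{prop}

\section{Structure of parafree groups}\label{Sec2}

In this section we prove Theorem~\ref{T2}. Throughout, $P$ is a non-trivial finitely generated residually--$p$ group whose pro--$p$ completion $\mathbf P$ is free, of rank $n$. We regard $P$ as a subgroup of $\mathbf P$.

\subsection{A recursive generating set}\label{Sec21}

Since $H_1(P)\otimes\ZZ_p\cong\ZZ_p^n$, the group $H_1(P)$ has rank $n$ and no $p$--torsion. Choose $x_1,\ldots,x_n\in P$ which map to a basis of $H_1(P)/\text{torsion}$. They generate $\mathbf P$ topologically, so they form a basis of $\mathbf P$. Hence they generate a free subgroup $F\subset P$ whose pro--$p$ completion is $\mathbf P$.

Set $P_0:=P$ and $P_{s+1}:=[P_s,P_s]P_s^p$. These are normal subgroups of $p$--power index with trivial intersection, and $P=P_sF$. The closure of $P_s$ in $\mathbf P$ is a free pro--$p$ group, and it is the pro--$p$ completion of both $P_s$ and $F\cap P_s$. This has two consequences.
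\begin{itemize}[nosep]
\item The group $H_1(P_s)$ has no $p$--torsion. Its torsion therefore dies in $P_s/P_{s+1}$, so that $(P_s)$ is a RFRS chain.
\item The group $H_1(F\cap P_s)$ embeds in $H_1(P_s)/\text{torsion}$ with finite index prime to $p$.
\end{itemize}

Once an element $t$ is chosen, we write $g_i:=t^igt^{-i}$ for $i\in\ZZ$. For a set $Y$ of group elements and a set $I$ of integers, we write $Y_I:=\{y_i\,|\,y\in Y,\ i\in I\}$.

\begin{prop}\label{recursion}
There exist a subgroup $H=P_s$, an epimorphism $\phi:H\to\ZZ$, a basis $\{t\}\sqcup Z$ of $F_H:=F\cap H$, and a finite subset $Y\subset H$ such that:
\begin{enumerate}[nosep]
\item $\phi(t)=1$, and $\phi$ vanishes on $Z$ and $Y$;
\item $H$ is generated by $t$, $Z$ and $Y$;
\item every $y\in Y$ belongs to the subgroup generated by $Z_{\geq0}$ and $Y_{\geq1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ be the kernel of the augmentation $\ZZ[P/F]\to\ZZ$. It is a finitely generated $\ZZ P$--module: if $h_1,\ldots,h_r$ generate $P$, then the elements $h_jF-F$ generate $M$. By the long exact homology sequence and Shapiro's lemma, $H_0(P;M)$ is the cokernel of $H_1(F)\to H_1(P)$. This is a finite group, of order $d$ prime to $p$. So $dM$ is contained in the product of the augmentation ideal with $M$. It follows that $M$ is a quotient of $(\ZZ P)^r/(\ZZ P)^rJ$ for some $r\times r$ matrix $J$ whose augmentation is $d$ times the identity.

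Each ring $\FF_p[P/P_s]$ is local, so $J$ is invertible over it, and hence also over $\QQ[P/P_s]$. By Theorems~\ref{luck} and~\ref{kielak}, there are a subgroup $H=P_s$ and a non-empty open set $U\subset H^1(H;\RR)\setminus\{0\}$ such that
\begin{equation}\label{novikov}
\Nov{H}\otimes_{\ZZ H}M=0\qquad\text{for all }\phi\in U.
\end{equation}
The Novikov ring only depends on the ray of $\phi$, so we may assume that $U$ is a cone. \\

We now choose $\phi\in U$ with $\phi(F_H)=\phi(H)=\ZZ$. Let $e$ be the index of the image of $F_H$ in $H_1(H)/\text{torsion}$, which is prime to $p$. Let $x:=x_1^{p^s}\in F_H$, let $\psi:P\to\ZZ$ be a homomorphism with $\psi(x_1)=1$, and let $\phi_0\in U$ be an integral class. For a large integer $k$, the class $ke\phi_0+\psi|_H$ lies in $U$. Its value on $x$ is congruent to $p^s$ modulo $e$, hence is prime to $e$. Let $\phi:H\to\ZZ$ be the epimorphism which is a positive multiple of this class. The index of $\phi(F_H)$ in $\ZZ$ divides both $e$ and $\phi(x)$, so it equals $1$.

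By Nielsen transformations, $F_H$ has a basis $\{t\}\sqcup Z$ with $\phi(t)=1$ and $\phi(Z)\subset\{0\}$. Since $H$ is finitely generated, we can choose a finite set $Y\subset N:=\ker\phi$ for which the second assertion holds. \\

The last assertion comes from a relative form of Sikorav's argument~\cite{Sik}. We have $P/F=H/F_H$ as $H$--sets, so $M$ is generated over $\ZZ H$ by the elements $v_y:=yF_H-F_H$, for $y\in Y$. By~\eqref{novikov}, each vector of the standard basis of $(\QQ H)^Y$ is a finite linear combination, with Novikov coefficients, of relations between the $v_y$. Discard from these coefficients all the terms on which $\phi$ exceeds a large constant. We obtain relations
$$v_y=\sum_{y'\in Y}c_{yy'}v_{y'}\quad\text{in }\QQ\otimes M,$$
where each $c_{yy'}\in\QQ H$ is supported on elements with $\phi\geq1$.

Let $N'\subset N$ be the subgroup generated by $Z_\ZZ$ and $Y_{\geq1}$. Every coset of $F_H$ in $H$ has a representative $g\in N$, which is unique up to right multiplication by $N\cap F_H=\gp{Z_\ZZ}\subset N'$. We can thus define a linear form $\chi$ on $\QQ[H/F_H]$ by setting, for $g\in N$, $\chi(gF_H):=1$ if $g\in N'$ and $\chi(gF_H):=0$ otherwise. For $g\in N$ and $i\geq1$ we have
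$$gt^iv_{y'}=gy'_iF_H-gF_H,$$
and $\chi$ vanishes on this element since $y'_i\in N'$. Hence $\chi(v_y)=0$, which means that $y\in N'$.

There is therefore an integer $k$ such that every $y\in Y$ lies in $\gp{Z_{\geq-k},Y_{\geq1}}$. Replacing $Y$ with $t^kYt^{-k}$ gives the third assertion, and preserves the other two.
\end{proof}

We fix this data for the rest of the section, and keep the notation $N=\ker\phi$. The pro--$p$ completion $\mathbf H$ of $H$ contains $H$ and is free on $\{t\}\sqcup Z$. The map $\phi$ extends to a continuous homomorphism $\phi:\mathbf H\to\ZZ_p$.

\subsection{Two solutions of the recursion}\label{Sec22}

Let $\Phi$ be the free group on formal letters $z_i$ and $y_i$, for $z\in Z$, $y\in Y$ and $i\in\ZZ$. Let $\Phi_Z$ be the subgroup generated by the $z_i$. Let $\sigma$ be the automorphism of $\Phi$ which raises all indices by $1$, and $\pi:\Phi\to N$ the natural surjection. By Proposition~\ref{recursion}, there are an integer $c\geq1$ and words $W_y\in\Phi$, in the letters of $Z_{[0,c]}$ and $Y_{[1,c]}$, such that
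$$\pi(y_0)=\pi(W_y)\qquad\text{for all }y\in Y.$$

We can also solve these equations in $\Phi_Z$, provided that we kill all the letters of large index. For $k\in\ZZ$, define a homomorphism $\theta_k:\Phi\to\Phi_Z$ by
$$\theta_k(z_i)=\theta_k(y_i)=1\quad\text{if }i>k,\qquad\qquad\theta_k(z_i)=z_i\ \text{ and }\ \theta_k(y_i)=\theta_k(\sigma^iW_y)\quad\text{if }i\leq k.$$
This is a definition by descending induction on $i$, because $\sigma^iW_y$ only involves letters $z_j$ with $j\geq i$ and letters $y'_j$ with $j>i$. The same induction gives the following properties:
\begin{enumerate}[label=(\alph*),nosep]
\item $\theta_k(y_i)=\theta_k(\sigma^iW_y)$ for all $i\in\ZZ$;
\item $\theta_{k+1}\circ\sigma=\sigma\circ\theta_k$;
\item $\theta_k(y_i)$ only involves letters $z_j$ with $i\leq j\leq k$;
\item for $k'\geq k$, $\theta_k(w)$ is obtained from $\theta_{k'}(w)$ by erasing the letters of index $>k$.
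\end{enumerate}

\medskip
The next proposition is the central step of the proof.

\begin{prop}\label{twosol}
For $w\in\Phi$, we have $\pi(w)=1$ if and only if $\theta_k(w)=1$ for all $k$.
\end{prop}

\begin{proof}
Fix a finite sequence $\zeta=(\zeta_1,\ldots,\zeta_r)$ of elements of $Z$, with $r\geq0$. Let $\KK:=\FF_p(u_1,\ldots,u_r)$ be a field of rational functions, and set $u_{ab}:=u_{a+1}\cdots u_b$ for $0\leq a<b\leq r$. We consider matrices with rows and columns indexed by $0,\ldots,r$, and denote the matrix units by $e_{ab}$. For $z\in Z$, set
$$E_z:=\sum_{a\,:\,\zeta_a=z}e_{a-1,a}.$$
Call a homomorphism $\rho$ from $\Phi$ to the upper unitriangular matrices over a field extension of $\KK$ \emph{admissible} if, for all $z\in Z$, $y\in Y$, $w\in\Phi$ and $a<b$,
$$\rho(z_0)=I+E_z,\qquad\rho(\sigma w)_{ab}=u_{ab}\,\rho(w)_{ab},\qquad\rho(y_0)=\rho(W_y).$$

\emph{Step 1: any two admissible homomorphisms, possibly over different extensions, have their entries in $\KK$ and are equal.} The matrices $\rho(z_i)$ are prescribed. We show by induction on $b-a$ that the entries $\rho(y_0)_{ab}$ lie in $\KK$ and do not depend on $\rho$. The $(a,b)$ entry of a product of unitriangular matrices and their inverses is the signed sum of the $(a,b)$ entries of these matrices, plus a universal polynomial in their entries closer to the diagonal. So the vector $\xi:=(\rho(y_0)_{ab})_{y\in Y}$ satisfies a linear system
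$$\big(I-A(u_{ab})\big)\,\xi=\eta.$$
Here $\eta$ belongs to $\KK^Y$ and is independent of $\rho$, by the induction hypothesis. The matrix $A(\tau)$ has $(y,y')$ entry $\sum_{i=1}^c\epsilon_{y,y',i}\,\tau^i$, where $\epsilon_{y,y',i}$ is the exponent sum of $y'_i$ in $W_y$. The polynomial $\det(I-A(\tau))\in\FF_p[\tau]$ has constant term $1$, and $u_{ab}$ is transcendental over $\FF_p$. The system is thus invertible over $\KK$, which proves the claim. \\

\emph{Step 2: expansion at $u=(1,\ldots,1)$.} In the ring $\FF_p[[\tau_0,\ldots,\tau_r]]$, set $s_a:=1+\tau_a$. The quotients $s_{a-1}/s_a$ are algebraically independent, so $u_a\mapsto s_{a-1}/s_a$ embeds $\KK$ in the field of fractions of this ring. Compose the Magnus expansion of $\mathbf H$ with the substitution
$$X_t\mapsto\mathrm{diag}(\tau_0,\ldots,\tau_r),\qquad X_z\mapsto E_z.$$
This substitution converges, since monomials with more than $r$ factors $X_z$ are sent to $0$. We obtain a continuous upper triangular representation $\varrho_\zeta$ of $\mathbf H$. The diagonal entries of $\varrho_\zeta(g)$ are the $s_a^{\phi(g)}$, because this holds for $g\in\{t\}\sqcup Z$. In particular $\varrho_\zeta(N)$ is unitriangular. Conjugation by $\varrho_\zeta(t)$ multiplies the $(a,b)$ entry by $s_a/s_b=u_{ab}$. Hence $\rho_\zeta:=\varrho_\zeta\circ\pi$ is admissible.

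The coefficient of $\tau_0^{k_0}\cdots\tau_r^{k_r}$ in the $(0,r)$ entry of $\varrho_\zeta(g)$ is the coefficient of
$$X_t^{k_0}X_{\zeta_1}X_t^{k_1}\cdots X_{\zeta_r}X_t^{k_r}$$
in the Magnus expansion of $g$. Every monomial has this form for some $\zeta$, and the Magnus expansion is injective. Therefore
\begin{equation}\label{ker1}
\ker\pi=\bigcap_\zeta\ker\rho_\zeta.
\end{equation}

\emph{Step 3: expansion at $u=(0,\ldots,0)$.} Define a representation $\beta$ of $\Phi_Z$ by
$$\beta(z_i):=I+\sum_{a\,:\,\zeta_a=z}u_a^i\,e_{a-1,a}.$$
For $v\in\Phi_Z$, the entry $\beta(v)_{ab}$ is a Laurent polynomial in $u_{a+1},\ldots,u_b$. Its coefficient on $u_{a+1}^{i_{a+1}}\cdots u_b^{i_b}$ is the coefficient of
$$X_{\zeta_{a+1},i_{a+1}}\cdots X_{\zeta_b,i_b}$$
in the Magnus expansion of $v$ over $\FF_p$, given by $z_i\mapsto1+X_{z,i}$.

Let $w\in\Phi$. By (c), the exponents which occur in $\beta(\theta_k(w))$ are bounded below independently of $k$. By (d), the coefficient of a given monomial does not depend on $k$ once $k$ is at least as large as all its exponents. So the limit
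$$\rho'_\zeta(w):=\lim_{k\to+\infty}\beta(\theta_k(w))$$
exists coefficientwise, with entries in the domain $\FF_p[[u_1,\ldots,u_r]][(u_1\cdots u_r)^{-1}]$. Because of the lower bound on the exponents, these limits are compatible with products, so $\rho'_\zeta$ is a homomorphism. By (a) and (b), it is admissible over the field of fractions of this domain.

If $\theta_k(w)=1$ for all $k$, then $\rho'_\zeta(w)=I$ for all $\zeta$. Conversely, suppose that $\theta_k(w)\neq1$. Its Magnus expansion contains a monomial $X_{\zeta_1,i_1}\cdots X_{\zeta_r,i_r}$ with $r\geq1$ and all $i_a\leq k$. For this sequence $\zeta$ we get $\rho'_\zeta(w)_{0r}\neq0$. Therefore
\begin{equation}\label{ker2}
\bigcap_k\ker\theta_k=\bigcap_\zeta\ker\rho'_\zeta.
\end{equation}
By Step 1, $\rho_\zeta=\rho'_\zeta$ for every $\zeta$, so the proposition follows from~\eqref{ker1} and~\eqref{ker2}.
\end{proof}

The subgroup $\gp{Z_\ZZ}=N\cap F_H$ of $N$ is free on the $z_i$, and we identify it with $\Phi_Z$. Let $Q$ be the subgroup of $N$ generated by the finite set $Z_{[1,c]}\cup Y_{[1,c]}$.

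\begin{cor}\label{freeprod}
The natural homomorphism $\gp{Z_{\leq0}}*Q\to N$ is injective.
\end{cor}

\begin{proof}
By Proposition~\ref{twosol}, each $\theta_k$ factors through $N$. By the same proposition and (d), a non-trivial element of $N$ has a non-trivial image under $\theta_k$ for all large $k$. Consider a non-empty alternating product of non-trivial elements of $\gp{Z_{\leq0}}$ and of $Q$. For large $k$, the map $\theta_k$ fixes the factors of the first kind. By (c), it sends those of the second kind to non-trivial elements of $\gp{Z_{\geq1}}$. The image of the product is thus non-trivial in $\Phi_Z=\gp{Z_{\leq0}}*\gp{Z_{\geq1}}$.
\end{proof}

\subsection{Splitting of the subgroup $H$}\label{Sec23}

Let $B:=\gp{Z,Q}$, which is the free product $\gp{Z}*Q$ by Corollary~\ref{freeprod}. It contains $Y$, because of the words $W_y$. Consequently
$$t^{-1}Qt=\gp{Z_{[0,c-1]},Y_{[0,c-1]}}\subset B.$$

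\begin{lem}\label{Qfree}
The group $Q$ is free.
\end{lem}

\begin{proof}
By Grushko's theorem, $Q$ is the free product of a free group and of finitely generated groups $Q_1,\ldots,Q_l$ which are non-trivial, freely indecomposable and not infinite cyclic. Suppose that $l\geq1$. By Kurosh's subgroup theorem, applied in $B=\gp{Z}*Q$, each $t^{-1}Q_jt$ is conjugate in $B$ to a subgroup of some $Q_{j'}$. The map $j\mapsto j'$ has a periodic point $j$. Since $B\subset N$, we get an element $g\in H$ with $\phi(g)\geq1$ and $g^{-1}Q_jg\subset Q_j$.

Let $\mathbf Q$ be the closure of $Q_j$ in $\mathbf H$. The inclusion above becomes an equality in every finite continuous quotient of $\mathbf H$, so $g$ normalizes $\mathbf Q$. Thus $\mathbf L:=\mathbf Q\,\ov{\gp{g}}$ is a closed subgroup of $\mathbf H$, and it is free pro--$p$ of some finite rank $d$. The map $\phi$ vanishes on $\mathbf Q$ and is injective on $\ov{\gp{g}}\cong\ZZ_p$. Hence $\mathbf Q\,\ov{\gp{g^{p^k}}}$ has index $p^k$ in $\mathbf L$, and rank $1+p^k(d-1)$. But its number of generators is bounded independently of $k$, so $d=1$. Then $\mathbf L\cong\ZZ_p$, and $\phi$ is injective on $\mathbf L$ since it is non-zero. This gives $\mathbf Q=1$, a contradiction.
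\end{proof}

\begin{prop}\label{HNN}
The group $H$ is the HNN extension of the finitely generated free group $B$, with stable letter $t$ and associated subgroups $Q$ and $t^{-1}Qt$.
\end{prop}

\begin{proof}
Let $\wt H$ be this HNN extension. The natural map $\wt H\to H$ is onto, since $B$ contains $Z$ and $Y$. Let $C$ be the subgroup of $\wt H$ generated by $Q$ and by the $t^izt^{-i}$, for $z\in Z$ and $i\leq0$. It contains $B$ and satisfies $t^{-1}Ct\subset C$. It is a quotient of $\gp{Z_{\leq0}}*Q$, so it injects into $H$ by Corollary~\ref{freeprod}.

An element of the kernel of $\wt H\to H$ has exponent sum $0$ in $t$, so it is a product of elements $t^ibt^{-i}$ with $b\in B$. After conjugating by a power of $t$, we may assume that all the exponents $i$ are $\leq0$. The element then lies in $C$, and is therefore trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Proposition~\ref{HNN}, $H$ is the fundamental group of a finite aspherical $2$--complex, of Euler characteristic $\chi(B)-\chi(Q)=-|Z|$. Its first Betti number is the rank of $\mathbf H$, which is $|Z|+1$. Its second Betti number is thus $0$.

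As $H$ has finite index in $P$, the group $P$ is finitely presented, and $H_2(P;\QQ)=0$ by the transfer. It is torsion-free, being a subgroup of $\mathbf P$, so it has cohomological dimension at most $2$ by Serre's theorem~\cite[Thm.~VIII.3.1]{Bro}. A projective resolution of length $2$ then exhibits $H_2(P)$ as a subgroup of a free abelian group. Since it has rank $0$, it is trivial.
\end{proof}

We will use Theorem~\ref{T2} in the following form.

\begin{cor}\label{invisible}
Let $G$ be a finitely generated group with the same nilpotent quotients as $F_n$. Then $R:=\G_\omega G$ is the normal closure of finitely many elements, and $R=[G,R]$.
\end{cor}

\begin{proof}
The group $G/R$ is finitely generated and parafree. It is finitely presented by Theorem~\ref{T2}, which gives the first assertion. Moreover $H_2(G/R)=0$ and $H_1(G)\to H_1(G/R)$ is bijective, so $R/[G,R]=0$ by Theorem~\ref{stallings}.
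\end{proof}

\paragraph{Remark:}
The proof of Proposition~\ref{HNN} shows that $H$ is an ascending HNN extension of the free group $C$. Hence $P$ is coherent by~\cite{FH}, and virtually free-by-cyclic by~\cite{FLS}. Corollary~\ref{invisible} also shows that Levine's algebraic closure $\widehat F_n$ is residually nilpotent. Indeed, by~\cite{Lev}, $\widehat F_n$ is a direct limit of finitely presented groups $G$ such that $F_n\to G$ is bijective on every $N_q$, and it has no non-trivial finitely normally generated subgroup $R$ with $R=[\widehat F_n,R]$. So every $\G_\omega G$ has trivial image in $\widehat F_n$, and these images exhaust $\G_\omega\widehat F_n$.

\section{Classification of welded string links}\label{Sec3}

In this section, all string links have $n$ components. We first put diagrams in a form which displays a group presentation. We then realize certain changes of presentation by concordances.

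\subsection{Diagrams associated to systems of equations}\label{Sec31}

\begin{de}
A \emph{system} $S$ is a finite ordered set $A$ of names, distinct from the $m_i$, together with an index $i(a)\in\{1,\ldots,n\}$ and a word $w_a$ on $A\cup\{m_1,\ldots,m_n\}$ for each $a\in A$. Its group is
$$G_S:=\gp{m_1,\ldots,m_n,A\,|\,a=m_{i(a)}^{w_a}\text{ for }a\in A}.$$
Given words $\lambda=(\lambda_1,\ldots,\lambda_n)$ on the same letters, $D(S,\lambda)$ is the word diagram whose $i^{th}$ strand is
$$\mk{m_i}\Big(\prod_{a\,:\,i(a)=i}w_a\mk{a}w_a^{-1}\Big)\,\lambda_i,$$
the product being taken in the order of $A$.
\end{de}

The group of $D(S,\lambda)$ is $G_S$, and the word read along the $i^{th}$ strand is freely equal to $\lambda_i$. In the presentation complex of $G_S$, the boundary of the $2$--cell associated to $a$ is $a-m_{i(a)}$. So $H_2(G_S)=0$, and the $m_i$ form a basis of $H_1(G_S)$. By Theorem~\ref{stallings}, the map $F_n\to G_S$ is bijective on every $N_q$.

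\begin{lem}\label{normal}
Every welded string link is represented by a diagram $D(S,\lambda)$ whose longitudes are the $\lambda_i$.
\end{lem}

\begin{proof}
Take a word diagram, and use (W1) next to each $\mk{m_i}$ so that the word $\lambda_i$ read along the $i^{th}$ strand is the longitude. For any other mark $a$ on this strand, set $i(a):=i$, and let $w_a$ be the word read from $\mk{m_i}$ to $\mk{a}$. Order the marks as they appear along the strands. The resulting diagram $D(S,\lambda)$ has the same marks as the original one, and the words carried by corresponding segments are freely equal. The two diagrams are thus related by (W2).
\end{proof}

We say that a system $S'$ \emph{contains} $S$ if the names of $S$ are names of $S'$, with the same order, indices and words. The words attached to the additional names are arbitrary, and may involve these names themselves.

\begin{lem}\label{extension}
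If $S'$ contains $S$, and the $\lambda_i$ are words on the generators of $G_S$, then $D(S,\lambda)\sim D(S',\lambda)$.
\end{lem}

\begin{proof}
Start from $D(S,\lambda)$. For each additional name $a$, let a circle be born and put the mark $\mk{a}$ on it. Once all these marks exist, use (W2) to insert each word $w_aw_a^{-1}$ at its place on the strand $i(a)$. Finally, merge the circle carrying $\mk{a}$ into this strand, between $w_a$ and $w_a^{-1}$. The result is $D(S',\lambda)$.
\end{proof}

\begin{lem}\label{replacement}
Let $S$ and $S'$ be two systems with the same ordered set of names and the same indices, and with respective words $w_a$ and $w'_a$. Suppose that $w_a=w'_a$ and $\lambda_i=\lambda'_i$ in the group $G_{S'}$, for all $a$ and $i$. Then $D(S,\lambda)\sim D(S',\lambda')$.
\end{lem}

Note that the equalities are not required to hold in $G_S$.

\begin{proof}
The marks cut the two diagrams into corresponding segments, and the words $u$ and $u'$ carried by two such segments are equal in $G_{S'}$. On each segment of $D(S,\lambda)$, change $u$ into $u'u'^{-1}u$ by (W2), and split off a circle carrying $u'^{-1}u$. We obtain $D(S',\lambda')$, together with circles which carry no marks and whose words are trivial in $G_{S'}$.

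Consider a segment $\mk{a}v\mk{b}$ of $D(S',\lambda')$. The circles lie outside this segment. So (W2) and (W3) allow us to insert the relator $b^{-1}v^{-1}av$, or its inverse, at any point of a circle, without changing the words on the strands. These relators present $G_{S'}$. We can therefore reduce the word on each circle to the empty word. The circles then have no classical crossings, and can be removed by virtual moves and deaths.
\end{proof}

\subsection{Classification up to concordance}\label{Sec32}

The proof of the next proposition compares two solutions of a single system of equations. It is a diagrammatic version of Levine's argument that subgroups $R$ as below die in the algebraic closure~\cite{Lev}.

\begin{prop}\label{kill}
Let $S$ be a system, and $R$ a normal subgroup of $G_S$ which is the normal closure of finitely many elements and satisfies $R=[G_S,R]$. If $\lambda_i\equiv\lambda'_i\bmod R$ for all $i$, then $D(S,\lambda)\sim D(S,\lambda')$.
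\end{prop}

\begin{proof}
Let $X:=A\cup\{m_1,\ldots,m_n\}$. Set $i(m_k):=k$ and let $w_{m_k}$ be the empty word, so that $x=m_{i(x)}^{w_x}$ in $G_S$ for every $x\in X$. Let $r_1,\ldots,r_l$ be words on $X$ which normally generate $R$. Then $R=[G_S,R]$ is the normal closure of the elements $[x,r_j]=x^{-1}x^{r_j}$, since the $r_j$ become central when these are killed.

Introduce new names $b_{x,j}$, for $x\in X$ and $1\leq j\leq l$, with index $i(x)$. Let $f_0$ and $f_1$ be the homomorphisms from the free group on $X$ and these new names to $G_S$ which send each $x\in X$ to itself and satisfy
$$f_0(b_{x,j})=x,\qquad f_1(b_{x,j})=x^{r_j}.$$
Any $g\in R$ is a product of conjugates of elements $(x^{-1}x^{r_j})^{\pm1}$ by words on $X$. Replacing each $x^{-1}x^{r_j}$ by $x^{-1}b_{x,j}$, we get a word $\wt g$ such that
$$f_0(\wt g)=1,\qquad f_1(\wt g)=g.$$
Choose such words $\wt r_j$ for the $r_j$, and $\wt g_i$ for the elements $\lambda_i^{-1}\lambda'_i$. Set $\wt\lambda_i:=\lambda_i\wt g_i$.

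We define three systems $\wt S$, $S_0$ and $S_1$ containing $S$. In each of them the names $b_{x,j}$ are added after those of $S$, in the same order. The word attached to $b_{x,j}$ is
$$w_x\wt r_j\ \text{ in }\wt S,\qquad w_x\ \text{ in }S_0,\qquad w_xr_j\ \text{ in }S_1.$$
The new relations of $G_{S_0}$ say that $b_{x,j}=x$, and those of $G_{S_1}$ say that $b_{x,j}=x^{r_j}$. So $f_0$ and $f_1$ induce isomorphisms $G_{S_0}\cong G_S$ and $G_{S_1}\cong G_S$. It follows that
$$w_x\wt r_j=w_x\ \text{ and }\ \wt\lambda_i=\lambda_i\ \text{ in }G_{S_0},\qquad\qquad w_x\wt r_j=w_xr_j\ \text{ and }\ \wt\lambda_i=\lambda'_i\ \text{ in }G_{S_1}.$$
Lemma~\ref{extension} gives the two outer concordances below, and Lemma~\ref{replacement} gives the two inner ones:
$$D(S,\lambda)\sim D(S_0,\lambda)\sim D(\wt S,\wt\lambda)\sim D(S_1,\lambda')\sim D(S,\lambda').\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
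Concordant string links have the same Milnor invariants by Proposition~\ref{invariance}. Conversely, let $L$ and $L'$ have the same Milnor invariants. Represent them by $D(S,\lambda)$ and $D(S',\lambda')$ as in Lemma~\ref{normal}, with disjoint sets of names. Let $T$ be the system obtained by listing $S$ and then $S'$. By Lemma~\ref{extension}, $L\sim D(T,\lambda)$ and $L'\sim D(T,\lambda')$.

The maps from $F_n$ to $G_S$, $G_{S'}$ and $G_T$ are bijective on every $N_q$, and they commute with the natural maps $G_S\to G_T$ and $G_{S'}\to G_T$. The equality of the Milnor invariants thus means that $\lambda_i=\lambda'_i$ in $N_qG_T$ for every $q$, that is, $\lambda_i\equiv\lambda'_i\bmod\G_\omega G_T$. By Corollary~\ref{invisible}, Proposition~\ref{kill} applies to $R=\G_\omega G_T$. Hence $D(T,\lambda)\sim D(T,\lambda')$, and $L\sim L'$.
\end{proof}

Corollary~\ref{C1} is a special case of Theorem~\ref{T1}.

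\begin{proof}[Proof of Corollary~\ref{C2}]
Concordance implies cut-concordance, which preserves the Milnor invariants~\cite{AMYcut}. By Theorem 1 and Corollary 2 of~\cite{Col}, each of conditions 3 and 4 is equivalent to the equality of all Milnor invariants. The four conditions are therefore equivalent by Theorem~\ref{T1}.

To decide them, run two searches in parallel. The first enumerates the finite sequences of moves on Gauss diagrams, and looks for a concordance. The second computes the Milnor invariants of increasing length, and looks for a difference. By Theorem~\ref{T1}, exactly one of them stops.
\end{proof}

\section{The case of welded links}\label{Sec4}

Cutting a welded link $L$ at one point of each component gives a welded string link $L^\circ$ whose closure is $L$. The Milnor invariant $\ov\mu_I(L)$ is the residue class of $\mu_I(L^\circ)$ modulo the greatest common divisor of certain invariants of $L^\circ$ of smaller length~\cite{Mil,Chr}. By induction on the length, all the Milnor invariants of $L$ vanish if and only if all those of $L^\circ$ do.

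\begin{proof}[Proof of Corollary~\ref{C3}]
If all the Milnor invariants of $L$ vanish, then $L^\circ$ is concordant to the trivial string link by Theorem~\ref{T1}. Closing every diagram of this concordance turns its disks into annuli, and gives a concordance from $L$ to the unlink. The converse follows from Proposition~\ref{invariance}. The algorithm is that of Corollary~\ref{C2}, applied to $L^\circ$ and the trivial string link.
\end{proof}

Theorem 2 of~\cite{Col} states that two welded links are $w_q$--concordant if and only if they have equivalent $q$--nilpotent peripheral systems. Such a system consists of $N_qG_D$ together with the meridians and longitudes. The following example shows that these systems, even taken for all $q$, do not determine the concordance class. The underlying phenomenon is of the kind studied by J. C. Cha and K. Orr for $3$--manifolds~\cite{CO}.

\paragraph{Example:}
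Consider three marks $x$, $y$, $z$, and the words $a:=[x,y]$ and $w:=[a,z]$. Let $L$ and $L'$ be the welded links whose three circles carry
$$L:\ \ (\mk{x}y^2),\ \ (\mk{y}),\ \ (\mk{z}a^3),\qquad\qquad L':\ \ (\mk{x}y^2),\ \ (\mk{y}w),\ \ (\mk{z}a^3).$$
The group of $L$ is $G=\gp{x,y,z\,|\,[x,y^2],[z,a^3]}$, and the group $G'$ of $L'$ has the additional relator $[y,w]$. The longitudes are $(y^2,1,a^3)$ and $(y^2,w,a^3)$. \\

Since $[x,y^2]=a\,a^y$, we have $a^y=a^{-1}$ in $G$. Hence $[a^k,y]=a^{-2k}$ for all $k$, and the order of $a$ in $N_qG$ is a power of $2$. In this quotient $a$ is therefore a power of $a^3$, so it commutes with $z$ and $w=1$. Thus $L$ and $L'$ have the same $q$--nilpotent peripheral system, and they are $w_q$--concordant, for every $q$. \\

To see that they are not concordant, endow $V:=\QQ^2\times\QQ/\ZZ$ with the group law
$$(v,s)(v',s'):=(v+v',\,s+s'+v_1v_2').$$
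Let $\iota$ be the involution $(v,s)\mapsto(-v,s)$, and let $\Omega:=V\rtimes\gp{\iota}$. Send $x$ to $((1,0),0)$, $y$ to $\iota$, and $z$ to $((0,\frac16),0)$. Then $a$ is sent to $((-2,0),0)$, the word $w$ to the central element $(0,-\frac13)$, and $[z,a^3]$ to the identity. So we get a homomorphism $f:G'\to\Omega$ for which $f(w)$ has order $3$.

Satoh's Tube map associates to a welded link a link of tori in $S^4$ with the same group. The image of the fundamental group of each boundary component of the exterior is generated by the corresponding meridian and longitude~\cite{Sat,Chr,AMYgraph}. If $L$ and $L'$ were concordant, their tubes would be concordant in $S^4\times[0,1]$, by~\cite[Prop.~4.8]{BC}. Let $W$ be the exterior of such a concordance, and $X'\subset W$ the exterior of the tube of $L'$. By Alexander duality, $H_*(W,X')=0$.

We claim that $f$ extends to $\pi_1(W)$. The group $\Omega$ is obtained from $\ZZ/2$ by an extension with kernel $\QQ^2$, on which $\ZZ/2$ acts by the sign, followed by a central extension with kernel $\QQ/\ZZ$. The successive obstructions lie in $H^2(W,X';\ZZ/2)$, in $H^2(W,X';\QQ^2)$ with twisted coefficients, and in $H^2(W,X';\QQ/\ZZ)$. The first and third groups vanish. So does the second: the cellular chain complex of $(W,X')$ with coefficients in $\ZZ$ twisted by the sign is finitely generated, free, and acyclic modulo $2$, hence rationally acyclic.

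Now the boundary components corresponding to the second component of $L$ and of $L'$ are the two ends of a product in $\partial W$. Their fundamental groups therefore have conjugate images in $\Omega$. For $L$, the longitude is trivial, so the image is generated by a conjugate of $f(y)=\iota$ and has order $2$. For $L'$, the image contains $f(w)$, which has order $3$. This contradiction shows that $L$ and $L'$ are not concordant.

\end{document}
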